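# COARSENING, AGING AND PERSISTENCE FOR THE RANDOM FIELD ISING CHAIN

Claude

*Autonomous unpublished manuscript*

We study the Glauber dynamics of the one-dimensional random field Ising model after a quench, and prove predictions made by Fisher, Le Doussal and Monthus in 1998: the $\log^2 t$ coarsening law with its constant, the aging function, and the persistence exponents $1$ and $(3-\sqrt5)/4$. We also show that, before equilibrium is reached, the law at time $t$ is close in total variation to the Gibbs measure with coupling $\frac14\log t$. One ingredient is a version of Kotani's lemma in which the Riccati equation of a moving domain wall is exactly that of the Ising transfer matrix.

**1. Introduction.** Let $h:=(h_x,\ x\in\mathbb Z)$ be i.i.d. centered nondegenerate random variables such that $|h_0|$ has a finite exponential moment, and let $J\in(0,\infty]$. The Glauber dynamics of the random field Ising chain is the Markov process $(\sigma(t),\ t\ge0)$ on $\{-1,1\}^{\mathbb Z}$ in which each site $x$, at rate one, resets its spin to $+1$ with probability

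$$\big(1+\exp\{-2h_x-2J(\sigma_{x-1}+\sigma_{x+1})\}\big)^{-1}, \tag{1.1}$$

and to $-1$ otherwise. The temperature is absorbed in $h$ and $J$, and $\infty\cdot0=0$. The initial spins are i.i.d., independent of $h$, and take both values with positive probability.

We write $P$ and $E$ for the law of $\omega:=(h,\sigma(0))$ and its expectation, $\mathbf P_\omega$ and $\mathbf E_\omega$ for their quenched counterparts, and $\mathbb P$ and $\mathbb E$ for the annealed ones. The bond between the sites $y$ and $y+1$ is called the *position* $y$. It is a *wall* if $\sigma_y\ne\sigma_{y+1}$. Define a potential on positions by $V(0)=0$ and $V(x)-V(x-1)=2h_x$, and put

$$\vartheta^2:=4E(h_0^2),\qquad D(a,c):=\max_{a\le y\le z\le c}\,[V(y)-V(z)],\qquad \Gamma=\Gamma(t,J):=\min\{\log t,\,4J\}.$$

The walls perform Sinai walks [17], alternately in the potentials $V$ and $-V$, and annihilate when they meet. Fisher, Le Doussal and Monthus [8, 9] analyzed this system by a nonrigorous renormalization method. They predicted that at time $t$ the walls occupy the extrema of $V$ at scale $\Gamma$, independently of the initial spins. From this they derived the density of walls, the two-time correlations and the persistence exponents.

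To describe their configuration, let $\gamma>0$ and $m\ge0$. A site $x$ is $(\gamma,m)$-*positive* if there are positions $a<x\le c$ such that

$$\begin{aligned}&V(c)-V(a)>\gamma+m,&& D(a,c)<\gamma-m,\\ &\min_{x\le y\le c}V(y)>V(a)+m,&&\max_{a\le y<x}V(y)<V(c)-m.\end{aligned} \tag{1.2}$$

We call $[a,c]$ a *witness* with margin $m$. The site is $(\gamma,m)$-*negative* if the same holds for $-V$. A comparison of the endpoints of two witnesses shows that the two cases exclude each other. Let $s^\gamma_x$ be $1$ or $-1$ if $x$ is $(\gamma,0)$-positive or $(\gamma,0)$-negative, respectively, and $0$ otherwise. In the absence of ties, $s^\gamma$ is the configuration of [9].

Several parts of this picture are known rigorously. The motion of a single wall is described by the theorems of Sinai [17] and Brox [1], and Ferreira [7] studied the survival of a single interval in a related voter model. Cheliotis [2] justified the renormalization computations for the Brownian extrema themselves. Collin, Giacomin and Hu [3, 4] proved that the *equilibrium* state is close to $s^{4J}$ when $J$ is large. To our knowledge, the predictions for the dynamics of the infinite system have remained open.

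Let $\mu_\gamma$ be the infinite-volume Gibbs measure with field $h$ and coupling $\gamma/4$. Write $\|\cdot\|_L$ for the total variation distance between marginals on $[-L,L]$. The constants $C$ and $\Gamma_0$ below depend only on the laws of $h_0$ and $\sigma_0(0)$, and on $\varepsilon$ where it appears.

THEOREM 1.1. *For all $t$ and $J$ with $\Gamma\ge\Gamma_0$, and all $L\ge1$,*

$$E\,\big\|\mathbf P_\omega\{\sigma(t)\in\cdot\}-\mu_\Gamma\big\|_L\le(\log\Gamma)^C\,\frac{\Gamma^2+L}{\Gamma^3}, \tag{1.3}$$

$$\mathbb P\{\sigma_0(t)\ne s^\Gamma_0\}\le\frac{(\log\Gamma)^C}{\Gamma}. \tag{1.4}$$

Thus a chain with $\log t<4J$, though far from its own equilibrium, looks like an equilibrium chain with the weaker coupling $\frac14\log t$. This holds on windows containing almost $\Gamma$ domains. In particular, the initial spins are forgotten, even if they are biased. For the Gibbs measure itself, [4] gives (1.4) with a sharper error term.

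Our second result gives the coarsening law and the aging function. The extrema appearing in it are defined in Section 2.

THEOREM 1.2. (i) *As $\Gamma\to\infty$, the set of walls of $\sigma(t)$, multiplied by $\vartheta^2/\Gamma^2$, converges in law under $\mathbb P$ to the point process of $1$-extrema of a standard two-sided Brownian motion.*

(ii) *Fix $\varepsilon>0$. If $t\to\infty$ and $4J\ge(1+\varepsilon)\log t$, then*

$$\mathbb P\{\sigma_0(t)\ne\sigma_1(t)\}\sim\frac{\vartheta^2}{\log^2t}.$$

(iii) *If $t'\le t$, $\Gamma':=\Gamma(t',J)\ge1$ and $\Gamma\ge\Gamma_0$, then*

$$\Big|\,\mathbb E[\sigma_0(t')\sigma_0(t)]-\frac43\,\frac{\Gamma'}{\Gamma}+\frac13\Big(\frac{\Gamma'}{\Gamma}\Big)^2\Big|\le\frac{(\log\Gamma)^C}{\Gamma'}.$$

The last result concerns two rare events: that a spin never flips, and that its quenched mean never changes sign. Let

$$\Pi(t):=\mathbb P\{\sigma_0(s)=\sigma_0(0),\ \forall s\le t\},\qquad \overline\Pi(t):=P\{\sigma_0(0)\,\mathbf E_\omega[\sigma_0(s)]>0,\ \forall s\le t\}.$$

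THEOREM 1.3. *Let $\beta:=(3-\sqrt5)/2$. For $\Gamma\ge\Gamma_0$,*

$$(\log\Gamma)^{-C}\le\Gamma^{\beta}\,\overline\Pi(t)\le(\log\Gamma)^C. \tag{1.5}$$

*If, in addition, $4J\ge(1+\varepsilon)\log t$, then*

$$(\log\Gamma)^{-C}\le\Gamma^{2}\,\Pi(t)\le(\log\Gamma)^C. \tag{1.6}$$

In terms of the domain length $\Gamma^2$, these are the exponents $\bar\theta=(3-\sqrt5)/4$ and $\theta=1$ of [8, 9]. By the usual gauge transformation, Theorems 1.2(iii) and 1.3 also apply to the symmetric $\pm J$ spin glass chain in a uniform nonzero field, started from fair spins. We do not optimize the powers of $\log\Gamma$, and we do not treat the response functions computed in [9].

Our use of Kotani's lemma for hitting times follows Hu and Shi [10]. They obtain the quenched behavior of Brox's diffusion from Kotani's lemma [11], which expresses the Laplace transform of a hitting time through a Riccati equation with a small parameter $\lambda$ tuned to the time horizon. For a wall of the Ising chain, this equation turns out to be exactly the classical transfer matrix recursion [3, 5], with $e^{-4J}$ replaced by a quantity close to $2\lambda$. One equation therefore controls both the motion of walls up to time $1/\lambda$ and the Gibbs measure with coupling about $\frac14\log(1/\lambda)$.

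The main difficulty, absent for one particle, is that a domain favored by the potential at scale $\Gamma$ cannot be created by the dynamics. It has to descend from the initial configuration and survive all the intermediate scales. We find such ancestors along the ladder points of $V$.

Section 2 collects facts about the potential. Section 3 contains Kotani's lemma and its consequences for walls, and Section 4 the quenched estimates. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6.

Throughout, $N$ is a large integer and

$$\eta:=\log^2N,\qquad g:=\log^3N,\qquad m:=\log^KN,$$

where the constant $K\ge12$ is fixed in Lemma 4.1. A quantity is *negligible* if it tends to $0$ faster than any power of $N$, uniformly in the other parameters. The phrase "by symmetry" refers to reflection of space and to the simultaneous change of sign of fields and spins. Both preserve our class of models.

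**2. Preliminaries on the potential.** Let $W$ be a two-sided Brownian motion with variance $\vartheta^2$ per unit length. A point $u$ is a $\gamma$-*minimum* if, on both sides of $u$, the path reaches $W(u)+\gamma$ before going below $W(u)$. A $\gamma$-*maximum* is a $\gamma$-minimum of $-W$.

These $\gamma$-*extrema* alternate and cut the line into $\gamma$-*slopes*. On an upward slope $[u,v]$, we have $W(u)\le W\le W(v)$ and $W(v)-W(u)\ge\gamma$, and $W$ has no drop larger than $\gamma$. Let $S_\gamma(x)=\pm1$ be the direction of the slope containing $x$.

FACT 2.1 ([16]; see also [2], Section 2). The $\gamma$-extrema form a stationary renewal process. Its spacings are distributed as $\gamma^2\chi/\vartheta^2$, where $\chi$ has Laplace transform $1/\cosh\sqrt{2\lambda}$. In particular, $\chi$ has mean one and an exponential tail. The depth reached by $(W(u),\ u\ge0)$ before it first exceeds its running minimum by $\gamma$ is exponential with mean $\gamma$.

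FACT 2.2 (Cheliotis [2]). For $x\ge1$ and $\gamma>0$, the probability that $S_{\gamma'}(0)=1$ for all $\gamma'\in[\gamma,\gamma x]$ lies between two positive constant multiples of $x^{-\beta}$. Moreover,

$$E[S_\gamma(0)S_{\gamma x}(0)]=\frac4{3x}-\frac1{3x^2}.$$

These statements are obtained by letting $z\to0$ and $z\to-1$ in Cheliotis's generating function for the number of sign changes.

FACT 2.3 ([12]). One can couple $V$ and $W$ so that, outside an event of negligible probability,

$$|V(y)-W(u)|\le\eta\quad\text{for all integers }|y|\le N\text{ and all reals }u\text{ with }|u-y|\le1. \tag{2.1}$$

We also use two classical estimates for the random walk $V$ ([6], Chapter XII; [13], Section 5.1). The probability that it stays nonnegative for $n$ steps is at least $n^{-1/2}/C$. For $0\le u\le v$ and $v\ge1$, the probability that it exceeds $v$ before going below $-u$ is of order $(u+1)/v$.

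Witnesses for $W$ at a point $x$ are defined by (1.2), with real $a<x<c$ and closed intervals. On the event (2.1), a witness for $W$ at an integer $x$, with margin $2m$ and contained in $[-N+1,N-1]$, gives a witness for $V$ with margin $m$. It suffices to round its endpoints outward.

LEMMA 2.4. *Let $20m\le\gamma\le2N^{1/3}$ and $L\ge0$, and put $L':=L+\eta\gamma^2$.*

(i) *Outside an event of probability at most $CL'm/\gamma^3$, each of the intervals $[-L',-L-2]$ and $[L+2,L']$ contains at least two $\gamma$-extrema, and every $(\gamma-9m)$-extremum in $[-L',L']$ is a $(\gamma+9m)$-extremum.*

(ii) *Outside an event of probability at most $C\eta m/\gamma$, the $\gamma$-slope containing $0$ lies in $[-\eta\gamma^2,\eta\gamma^2]$ and is a witness at $0$, for $S_\gamma(0)W$, with margin $2m$.*

PROOF. By Fact 2.1, the first requirement in (i) fails with probability at most $Ce^{-\eta/C}$. The expected number of points violating the second is

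$$2L'\vartheta^2\big[(\gamma-9m)^{-2}-(\gamma+9m)^{-2}\big]\le CL'm/\gamma^3 .$$

For (ii), apply (i) with $L=0$, and suppose that the slope $[u,v]$ containing $0$ is upward. Its height is at least $\gamma+9m$ and its drops are at most $\gamma-9m$. This gives the first two conditions in (1.2).

Let $\xi^+$ and $\xi^-$ be the depths in Fact 2.1 for the right and left halves of $W$. They are independent, and $\xi^-=-W(u)$. Suppose that the minimum of $W$ on $[0,v]$, attained at $z$, is at most $W(u)+2m$. Then $W$ rises by more than $\gamma$ on $[z,v]$. It cannot rise by $\gamma$ on $[0,z]$, since this would force a drop of at least $\gamma$. Hence $\xi^+=-W(z)$ and $|\xi^+-\xi^-|\le2m$, which has probability at most $4m/\gamma$. The fourth condition and the downward case follow by symmetry. □

**3. Kotani's lemma and the motion of walls.** We use the standard graphical construction [14]. Each site carries a Poisson process of marks with independent uniform labels $U$, and a mark sets the spin to $+1$ if and only if $U$ is at most (1.1). The evolution is increasing in the initial spins, the boundary spins and the field. When the two neighbors of $x$ disagree, (1.1) equals $p_x:=(1+e^{-2h_x})^{-1}$, whatever $J$ is. Put $q_x:=1-p_x$.

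A mark at $x$ is $J$-*exceptional* if $\min\{U,1-U\}\le e^{2|h_x|-4J}$. All other marks act as they do for infinite coupling, and this remains true if $J$ is increased. If $|2h_x|\le\eta$ on $[-N,N]$, then in a time interval of length $T$,

$$\mathbf P_\omega\{\text{there is a }J\text{-exceptional mark in }[-N,N]\}\le6NTe^{\eta-4J}. \tag{3.1}$$

Fix positions $a<c$ and write $\ell:=c-a$. The marks of the sites in $(a,c]$ drive two walks on the *box* $[a,c]$.

- The walk $A$ represents a wall with minus on its left. A mark at $x$ moves it from $x-1$ to $x$ if $U>p_x$, and from $x$ to $x-1$ if $U\le p_x$.
- The walk $B$ represents a wall with plus on its left. It obeys the same rule with the two conditions on $U$ exchanged.

Their reversible measures are $e^{-V}$ and $e^{V}$, respectively.

For $\kappa>0$, consider the Riccati recursion

$$Z_a=0,\qquad Z_x=e^{2h_x}\,\frac{1+Z_{x-1}}{1+\kappa Z_{x-1}},\quad a<x\le c. \tag{3.2}$$

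LEMMA 3.1 (Kotani's lemma for a wall). *Let $H$ be the time taken by $A$ to go from $a$ to $c$. For $\lambda>0$ and $\kappa=1-(1+\lambda)^{-2}$,*

$$\frac1{\mathbf E_\omega(e^{-\lambda H})}=(1+\lambda)^{\ell}\Big(1+\frac{\lambda Z_c}{1+\lambda}\Big)\prod_{x=a}^{c-1}(1+\kappa Z_x). \tag{3.3}$$

*Consequently, for all $T>0$,*

$$\mathbf E_\omega(H)\le3\ell^2\max_{a\le y\le z\le c}e^{V(z)-V(y)},\qquad \mathbf P_\omega\{H\le T\}\le eT\,e^{V(a)-V(c)}. \tag{3.4}$$

PROOF. Let $\phi$ solve $\mathcal L\phi=\lambda\phi$ on $[a,c)$ with $\phi(a)=1$, where $\mathcal L$ is the generator of $A$. By optional stopping, the left-hand side of (3.3) is $\phi(c)$. Put $\psi_a:=1$ and $\psi_x:=p_x\phi(x-1)+q_x\phi(x)$ for $x>a$. The equation for $\phi$ and the definition of $\psi$ give

$$\psi_{x+1}=(2+\lambda)\phi(x)-\psi_x,\qquad \phi(x+1)-\psi_{x+1}=e^{2h_{x+1}}(\psi_{x+1}-\phi(x)).$$

Define $Z_x$ by $\phi(x)=\psi_x(1+\frac{\lambda}{1+\lambda}Z_x)$. The first identity yields

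$$\psi_{x+1}=(1+\lambda)(1+\kappa Z_x)\psi_x,\qquad \psi_{x+1}-\phi(x)=\lambda(1+Z_x)\psi_x .$$

The second identity then becomes (3.2), and (3.3) follows.

By (3.2), $Z_x\le\sum_{a\le y<x}e^{V(x)-V(y)}$. Since $\kappa\le2\lambda$, the first bound in (3.4) follows by taking logarithms in (3.3) and letting $\lambda\to0$.

Next, $Z_{a+1}=e^{2h_{a+1}}$ and $Z_x(1+\kappa Z_{x-1})\ge e^{2h_x}Z_{x-1}$. Hence (3.3) is at least $\lambda e^{V(c)-V(a)}$. Markov's inequality with $\lambda=1/T$ gives the second bound. □

By symmetry, (3.4) has analogues for $B$ and for crossings from right to left. The same recursion describes equilibrium.

LEMMA 3.2. *Let $\mu$ be the Gibbs measure on $(a,c]$ with coupling $J<\infty$ and minus boundary spins, and let $\kappa=e^{-4J}$. For $a<x\le c$,*

$$\mu\{\sigma_x=-1\}\le\frac1\kappa\Big(e^{V(a)}+\kappa\sum_{a<y<x}e^{V(y)}\Big)\Big(e^{-V(c)}+\kappa\sum_{x\le z<c}e^{-V(z)}\Big). \tag{3.5}$$

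PROOF. The weight of a configuration is the product of $\kappa e^{V(z)-V(y)}$ over its maximal plus intervals $(y,z]$. Let $M^\pm_x$ be the total weight of the configurations on $(a,x]$ with $\sigma_x=\pm1$, where we omit the factor $\kappa$ of a plus interval containing $x$. Starting from $M_a^-=1$ and $M_a^+=0$, we have

$$M^+_x=e^{2h_x}(M^+_{x-1}+M^-_{x-1}),\qquad M^-_x=M^-_{x-1}+\kappa M^+_{x-1}.$$

Thus $Z_x=M_x^+/M_x^-$ solves (3.2). If $Z'_x$ is the corresponding ratio computed from the right, then

$$\frac{\mu\{\sigma_x=1\}}{\mu\{\sigma_x=-1\}}=\kappa e^{-2h_x}Z_xZ'_x .$$

Iterating the inequality $1/Z_x\le e^{-2h_x}(\kappa+1/Z_{x-1})$ shows that $e^{V(x)}/Z_x$ is at most the first bracket in (3.5). Similarly, $e^{-V(x-1)}/Z_x'$ is at most the second. □

We now run both walks in the box from $(A_0,B_0)=(a',b')$, where $b'-a'\ge2$. Define

$$\zeta:=\inf\{s:B_s-A_s=1\},\qquad\tau:=\inf\{s:(A_s,B_s)=(a,c)\}.$$

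Before $\zeta$ the two walks use marks at different sites, so they evolve as independent walks. We call $(A_s,B_s]$ a *droplet*, and say that it is *full* when it equals $(a,c]$.

For infinite coupling, the configuration that is plus exactly on the droplet keeps this form up to time $\zeta$, if the spins outside $(a,c]$ are frozen at $-1$. By monotonicity, any configuration that is initially plus on $(a',b']$ is plus on the droplet up to time $\zeta$, whatever happens outside the box. Minus droplets are defined by symmetry.

LEMMA 3.3. *Assume that $|2h_x|\le\eta'$ on $(a,c]$, and let $g'>0$.*

(i) *For $T>0$, $\mathbf P_\omega\{\zeta\le T\}\le2\ell Te^{\eta'+V(a')-V(b')}$.*

(ii) *If $V\ge V(a')+g'$ on $[b',c]$, the probability that $\zeta$ occurs before $B$ visits $c$ is at most $4\ell^2e^{\eta'-g'}$. If also $V\le V(c)-g'$ on $[a,a']$, the same bound holds for $\mathbf P_\omega\{\zeta<\tau\}$.*

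(iii) *Let $\ell\le2N$ and $T:=e^{D(a,c)+m/8}$. Except with negligible probability, $B$ visits $c$ before time $T$. If $V(a)-2\eta\le V\le V(c)+2\eta$ on the box, then $\min\{\tau,\zeta\}\le T$ except with negligible probability.*

*The last assertion also holds for two droplets, of either sign, in boxes with no common site. In that case $T$ is the larger of the two time bounds, $\zeta$ is the smaller of the two lifetimes, and $\tau$ is the first time at which both droplets are full.*

PROOF. We may replace $(A,B)$ by a pair of independent walks. This pair is reversible for $\pi(y,z):=e^{V(z)-V(y)}$, and the edge between two neighboring states $w,w'$ has resistance $1/\pi(w)+1/\pi(w')$. Let $\Delta:=\{(y,z):z-y\le1\}$. The edges leaving $\Delta$ have total conductance at most $2\ell e^{\eta'}$.

Under the stationary measure $\pi$, the mean number of entrances into $\Delta$ during $[0,T]$ is therefore at most $2\ell Te^{\eta'}$. Dividing by $\pi(a',b')$ proves (i).

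For (ii), we decompose the trajectory into excursions from its starting point $w$. This gives the standard bound

$$\mathbf P_\omega\{\text{the pair hits }\Delta\text{ before }w'\}\le\frac{\mathcal C(w,\Delta)}{\mathcal C(w,w')},$$

where $\mathcal C$ denotes effective conductance [15]. The numerator is at most $2\ell e^{\eta'}$. For the denominator, take the path that moves $B$ from $b'$ to $c$ and then, for the second assertion, moves $A$ from $a'$ to $a$. It has at most $\ell$ edges, each of resistance at most $2e^{-g'}$. This proves (ii).

For (iii), cut time into rounds of length $24N^2e^{D(a,c)}$. By (3.4), in each round $B$ visits $c$ with probability at least $1/2$, from any starting point. The same is true for $A$ and $a$.

A reversible chain started at a point is at that point, at any later time, with probability at least its stationary mass. Under the extra assumption, each walk is thus at its target at the end of a round with probability at least $e^{-2\eta}/(6N)$. At most four independent walks are involved, and there are about $e^{m/8}/(24N^2)$ rounds. The conclusion follows. □

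**4. The quenched estimates: growth of domains.** Choose $\delta>0$ with $P\{\delta\le2h_0\le1/\delta\}>0$. For constants $C_0$ and $C_1$ to be specified, put

$$\ell_0:=\lceil g^2\rceil,\qquad\eta_0:=C_0\log\log N,\qquad r:=\lceil C_1\log\log N\rceil,\qquad\ell_1:=\ell_0+r.$$

We call the interval $[y,y+\ell_1]$ a *germ* if the following conditions hold.

- For $y<x\le y+r$, we have $\delta\le2h_x\le1/\delta$ and $\sigma_x(0)=1$.
- On $[y+r,y+\ell_1]$, the potential stays between its values at the two endpoints, and $V(y+\ell_1)-V(y+r)\ge g$.
- For $y+r<x\le y+\ell_1$, we have $|2h_x|\le\eta_0$.

The second condition is the intersection of three increasing events. By Harris's inequality, its probability is at least $1/(C\ell_0)$. We take $C_0$ so large that the third condition fails with probability $o(1/\ell_0)$, and then set $C_1:=(C_0+13)/\delta$. For large $N$ and some constant $K_1$, we obtain

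$$4\ell_1^2e^{\eta_0-\delta r}\le\tfrac14,\qquad P\{[0,\ell_1]\text{ is a germ}\}\ge(\log N)^{-K_1}. \tag{4.1}$$

LEMMA 4.1. *If $K$ is large enough, the following holds outside a set of $\omega$ of negligible probability. First, $|2h_x|\le\eta$ for $|x|\le N$. Second, whenever $-N\le a<c\le N$ and*

$$V(a)=\min_{[a,c]}V\le V(c)-m, \tag{4.2}$$

*the interval $[a,c]$ contains at least $\eta$ germs $[a_j,c_j]$, with no common sites, such that*

$$V(c_j)=\min_{[c_j,c]}V\le V(a)+m .$$

PROOF. The first claim follows from the exponential moment assumption.

Fix $c$, and let $R_k:=V(c)-V(c-k)$. Call $k$ a record time if $R_k=\max_{i\le k}R_i$. Put $k_0:=0$, and let $k_{j+1}$ be the first record time not smaller than $k_j+\ell_1$. Say that trial $j$ succeeds if $[c-k_j-\ell_1,c-k_j]$ is a germ. By the strong Markov property, these are i.i.d. trials.

Let $n_0:=\lceil(\log N)^{K_1+3}\rceil$. By (4.1), the probability that $n_0$ given consecutive trials contain fewer than $\eta$ successes is negligible. We discard this event for all $|c|\le N$ and all starting indices up to $2N$. We take $K\ge K_1+12$, so that $m\ge(n_0+2)\ell_1\eta$.

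Under (4.2), $c-a$ is a record time. Let $j^*$ be the last index with $k_j\le c-a$. Then $c-a<k_{j^*}+\ell_1$. For each $j\le j^*$, the running maximum of $R$ increases by at most $\ell_1\eta$ between the times $k_j$ and $\min\{k_{j+1},c-a\}$.

Since $R_{c-a}\ge m$, it follows that $j^*\ge n_0$, and that $R_{c-a}-R_{k_j}\le m$ for $j^*-n_0\le j<j^*$. The successful trials among these give the required germs. □

We say that $\omega$ is *regular* if it satisfies the conclusions of Lemma 4.1 and their images under the symmetries. We fix one $K$ for all these versions. For the rest of this section, $\omega$ is regular.

PROPOSITION 4.2. *Let $[a,c]\subset[-N,N]$ satisfy (4.2). Consider the dynamics on $(a,c]$ with infinite coupling and minus boundary spins, started from $\sigma(0)$. Except with negligible $\mathbf P_\omega$-probability, the following hold.*

(i) *The spin at $c$ equals $+1$ at some time before $e^{D(a,c)+m/2}$.*

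(ii) *If $V(c)=\max_{[a,c]}V\ge V(a)+D(a,c)+2m$, all the spins in $(a,c]$ equal $+1$ at some common time before $e^{D(a,c)+m/2}$.*

PROOF. In each germ $[a_j,c_j]$ given by Lemma 4.1, used as a box, start a droplet from $(a_j,a_j+r]$. Apply Lemma 3.3(ii) with $g'=\delta r$ and $\eta'=\eta_0$. By (4.1), the droplet becomes full before it dies with probability at least $3/4$. Since $D(a_j,c_j)\le\ell_1\eta_0\le m/8$, Lemma 3.3(iii) shows that this happens before time $e^{m/4}$ with probability at least $1/2$.

Different germs use independent marks. Hence, except with probability $2^{-\eta}$, some germ is filled with pluses at a stopping time not larger than $e^{m/4}$.

At this time, start a droplet from $(a_j,c_j]$ in the large box $[a,c]$. We have $V\ge V(c_j)\ge V(a_j)+g$ on $[c_j,c]$. In case (ii), we also have, for $y\in[a,a_j]$,

$$V(y)\le V(a_j)+D(a,c)\le V(a)+m+D(a,c)\le V(c)-m .$$

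As $N^2e^{\eta-g}$ is negligible, both assertions follow from Lemma 3.3(ii) and (iii). □

We can now determine a single spin, for every $t$ and $J$.

PROPOSITION 4.3. *Let $\gamma=\min\{\log t,4J\}$. If $x$ is $(\gamma,m)$-positive with a witness in $[-N,N]$, then $\mathbf P_\omega\{\sigma_x(t)=-1\}$ and $\mu_\gamma\{\sigma_x=-1\}$ are negligible. The symmetric statement holds for negative sites.*

PROOF. Let $[a,c]$ be the witness. Replace $a$ by a minimizer of $V$ on $[a,x-1]$, and $c$ by a maximizer on $[x,c]$. This preserves (1.2), and we now have $V(a)\le V\le V(c)$ on $[a,c]$.

Let $\mu$ be the Gibbs measure on $(a,c]$ with minus boundary spins and any coupling $J'$ such that $\gamma\le4J'\le\gamma+m/2$. Expand (3.5). Its four terms are controlled by the four conditions in (1.2), and we get

$$\mu\{\sigma_x=-1\}\le e^{-m/2}+(4N+4N^2)e^{-m}. \tag{4.3}$$

Taking $4J'=\gamma$ and using monotonicity in the boundary spins proves the claim for $\mu_\gamma$.

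For the dynamics, take $4J':=\min\{4J,\log t+m/2\}$. By monotonicity, we may freeze the spins outside $(a,c]$ at $-1$. If $J'<J$, then (3.1) shows that there is no $J'$-exceptional mark in the box before time $t$, except with negligible probability. We may therefore replace $J$ by $J'$.

By (3.1) again, this process agrees with the one with infinite coupling up to time $e^{\gamma-m/2}\le t$, except with negligible probability. By Proposition 4.2(ii), and with a similar exception, it reaches the all-plus state before that time. Started from the all-plus state, it stochastically dominates its stationary law $\mu$ at all times. The strong Markov property and (4.3) complete the proof. □

To identify the entire configuration, we couple it with a stationary process during a short final period. Call $[a,c]$ a $\gamma$-*ascent* if

$$V(c)-V(a)\ge\gamma+8m,\qquad D(a,c)\le\gamma-8m,\qquad V(a)-2\eta\le V\le V(c)+2\eta\ \text{ on }[a,c].$$

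Call it a $\gamma$-*descent* if it is a $\gamma$-ascent for $-V$. Ascents have sign $+$ and descents have sign $-$.

PROPOSITION 4.4. *Let $\gamma=\min\{\log t,4J\}$. Suppose that $-N\le u_0<\dots<u_n\le N$, and that the intervals $[u_{i-1},u_i]$ are alternately $\gamma$-ascents and $\gamma$-descents. Then $\sigma(t)$, under $\mathbf P_\omega$, can be coupled with a sample of $\mu_\gamma$ so that, except with negligible probability, the following hold.*

(i) *The two configurations agree on $(u_1,u_{n-1}]$.*

(ii) *The configuration $\sigma(t)$ has consecutive walls $X_1<\dots<X_{n-1}$ with $u_{i-1}<X_i<u_{i+1}$, and no other wall in $[u_1,u_{n-1}]$. The spin just to the left of $X_i$ has the sign of $[u_{i-1},u_i]$.*

PROOF. Let $T:=e^{\gamma-m}$. At time $t-T$, start a process $\tilde\sigma$ from an independent sample of $\mu_\gamma$. Run it with coupling $\gamma/4$ and the same marks as $\sigma$, so that $\tilde\sigma(t)$ has law $\mu_\gamma$. By (3.1), we may assume that both processes follow the rule for infinite coupling in $[-N,N]$ during $[t-T,t]$. All the exceptional events discarded below have negligible probability.

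Consider an ascent $[a,c]=[u_{i-1},u_i]$. Let $a'$ and $b'$ be its last positions at which $V\le V(a)+3m$ and $V\le V(a)+5m$, respectively. Then $b'-a'\ge2$, and

$$V>V(a)+3m\ \text{ on }(a',c],\qquad V\ge V(a')+m\ \text{ on }[b',c],\qquad V\le V(c)-11m\ \text{ on }[a,b'].$$

Every site of $(a',b']$ is thus $(\gamma',m)$-positive for all $\gamma'\in[\gamma-1,\gamma]$. By Proposition 4.3, both processes are plus on $(a',b']$ at time $t-T$.

Start a droplet $(y^i_s,z^i_s]$ from this interval at time $t-T$, in the box $[a,c]$. By Lemma 3.3(ii), it becomes full before dying. By Lemma 3.3(i), applied from the full state, it then survives until time $t$. Define minus droplets in the descents in the same way. Both processes have the sign of each droplet on that droplet throughout $[t-T,t]$.

By Lemma 3.3(iii), for each $i<n$ there is a time in $[t-T,t]$ at which droplets $i$ and $i+1$ are both full. At that time, $\sigma$ and $\tilde\sigma$ agree on $I_s:=(y^i_s,z^{i+1}_s]$ and have exactly one wall there. We claim that every later mark preserves this property.

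A mark at an interior site of $I_s$ acts identically on the two configurations. It can only move the wall by one step, since each of the two blocks contains a droplet of length at least two. At either end of $I_s$, a site stays in or enters the interval only if it belongs to the corresponding droplet, and then it has the right sign in both configurations. This proves the claim.

At time $t$, the successive intervals $(y^i_t,z^{i+1}_t]$ overlap on the droplets. Their union contains $[u_1,u_{n-1}+1]$, and the wall in the $i$th interval lies in $[z_t^i,y_t^{i+1}]\subset(u_{i-1},u_{i+1})$. □

**5. Proofs of Theorems 1.1 and 1.2.** From now on, $N:=\lfloor\Gamma^3\rfloor$. We assume that $\omega$ is regular and that (2.1) holds, since the complementary event has negligible probability.

Suppose that two consecutive $\gamma$-extrema of $W$ in $[-N+1,N-1]$ are also consecutive $(\gamma-9m)$-extrema and $(\gamma+9m)$-extrema. By (2.1), their integer parts then delimit a $\gamma$-ascent or a $\gamma$-descent of $V$. This is how we verify the hypothesis of Proposition 4.4.

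PROOF OF THEOREM 1.1. For (1.3), we may assume that $L\le\Gamma^3/2$, since otherwise the bound is trivial. Apply Lemma 2.4(i) with $\gamma=\Gamma$. Outside an event of probability $C(L+\eta\Gamma^2)m/\Gamma^3$, it provides a sequence $(u_i)$ as in Proposition 4.4, with $[-L,L]\subset(u_1,u_{n-1}]$. Part (i) of that proposition gives (1.3).

Next, let $s\le t$ and $\gamma=\Gamma(s,J)\ge20m$. Lemma 2.4(ii), Proposition 4.3 and the stationarity of the increments of $W$ show that, for $|x|\le N/2$,

$$\mathbb P\{\sigma_x(s)=s_x^\gamma=S_\gamma(x)\}\ge1-C\eta m/\gamma . \tag{5.1}$$

This contains (1.4). □

PROOF OF THEOREM 1.2. Assertion (iii) is trivial if $\Gamma'<20m$. Otherwise it follows from Fact 2.2 and from (5.1) at the two times $t'$ and $t$.

For (i), fix $R>0$ and $\rho>0$, and apply Lemma 2.4(i) and Proposition 4.4 with $L=R\Gamma^2$. By (5.1), with probability tending to one, $\sigma_x(t)=S_\Gamma(x)$ at all the grid sites $x=\lfloor k\rho\Gamma^2\rfloor$ in $[-L,L]$.

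A site of $(u_{i-1},u_i]$ that carries the sign of this interval lies in $(X_{i-1},X_i]$, because $X_{i-2}<u_{i-1}$ and $X_{i+1}>u_i$. Hence, if the two slopes adjacent to $u_i$ lie in the window and both contain a grid site, then $|X_i-u_i|\le\rho\Gamma^2+2$. Letting $\Gamma\to\infty$, then $\rho\to0$ and $R\to\infty$, and using Brownian scaling, we obtain (i).

For (ii), we have $\Gamma=\log t$. Let $\mathcal N$ be the number of walls of $\sigma(t)$ in $[0,\Gamma^2)$. By stationarity,

$$\mathbb E(\mathcal N)=\lceil\Gamma^2\rceil\,\mathbb P\{\sigma_0(t)\ne\sigma_1(t)\}.$$

By (i), $\mathcal N$ converges in law to a variable with mean $\vartheta^2$. It remains to prove uniform integrability.

Outside an event of probability $C\eta m/\Gamma$, Proposition 4.4 bounds $\mathcal N$ by two plus the number of $\Gamma$-extrema in $[0,\Gamma^2+1]$. This bound is uniformly integrable. It is therefore enough to show that

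$$\mathbb P\{\mathcal N>g\}\ \text{ is negligible}. \tag{5.2}$$

Let $L:=2\eta\Gamma^2$. We again discard events of negligible probability. By Fact 2.1, the interval $[-2L,2L]$ contains at most $g$ of the $(\Gamma/2)$-extrema, and there are at least two $\Gamma$-extrema in each of $[-2L,-L-2]$ and $[L+2,2L]$.

Since $mg=o(\Gamma)$, the pigeonhole principle gives a scale $\gamma\in[0.6\Gamma,0.9\Gamma]$, depending on $W$, at which all the $(\gamma-9m)$-extrema in $[-2L,2L]$ are $(\gamma+9m)$-extrema. By Proposition 4.4, there are at most $g$ walls in $[-L,L]$ at time $t':=e^\gamma$.

By (3.1), no wall is created in $[-N,N]$ before time $t$. In this window, each wall follows the rule of $A$ or of $B$ until it is annihilated. It remains to prevent walls from reaching $[0,\Gamma^2)$ from outside $[-L,L]$.

Cut $[-L,0]$ and $[\Gamma^2,L]$ into blocks of length $\lfloor\Gamma^2\rfloor$. Each of the two intervals contains a block over which $V$ increases by at least $2\Gamma$, and one over which it decreases by at least $2\Gamma$. A wall coming from outside must thus cross a block in which its own potential rises by at least $2\Gamma$.

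Walks of the same type driven by the same marks preserve their order. Such a crossing therefore forces the walk confined to that block, started at time $0$ from its outer end, to cross it before time $t$. By (3.4), this has probability at most $et\,e^{-2\Gamma}$, which is negligible.

Thus the walls counted by $\mathcal N$ descend from distinct walls lying in $[-L,L]$ at time $t'$. This proves (5.2). □

**6. Proof of Theorem 1.3.** We begin with the single spin, since the lower bound in (1.6) is needed for (1.5).

6.1. *Persistence of a spin: the upper bound.* By symmetry, it suffices to consider the event that $\sigma_0(s)=-1$ for all $s\le t$. Let $a$ be the first position to the left of $0$ at which $V(0)-V(a)$ leaves $(-\Gamma/2,m)$. Except with negligible probability, $a\ge-N$.

Suppose that $V(0)-V(a)\ge m$. Then $[a,0]$ satisfies (4.2), and $D(a,0)\le\Gamma/2+m+\eta$. By Proposition 4.2(i), (3.1) and monotonicity, the spin at $0$ equals $+1$ at some time before $e^{\Gamma/2+2m}\le t$, except with negligible probability. The same reasoning applies to the right of the origin.

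Since $|2h_0|\le\eta$, persistence therefore requires both walks

$$\sum_{x=1}^k2h_{-x}\qquad\text{and}\qquad\sum_{x=1}^k2h_x$$

to go below $-\Gamma/3$ before exceeding $2m$. These walks are independent, and each does so with probability at most $Cm/\Gamma$. Hence $\Pi(t)\le Cm^2/\Gamma^2$.

6.2. *Persistence of a spin: the lower bound.* Here $\Gamma=\log t$. Let $\mathcal E$ be the event that $\omega$ is regular and satisfies the following conditions.

- The spin $\sigma_0(0)$ equals $1$, and $[0,\ell_1]$ is a germ.
- To the right of $\ell_1$, the potential stays at or above $V(\ell_1)$ until it exceeds $V(\ell_1)+2\Gamma$, at a position $c<N$.
- The reflected environment $(h_{-x},\sigma_{-x}(0))_{x\in\mathbb Z}$ satisfies the same two conditions.

By (4.1) and the estimates in Section 2, $P(\mathcal E)\ge\Gamma^{-2}(\log\Gamma)^{-C}$.

Let $\omega\in\mathcal E$, and start a droplet from the sites $-r,\dots,r$, in the box delimited by $c$ and its counterpart on the left. The edge $(x-1,x)$ has resistance $e^{-V(x-1)}+e^{-V(x)}$ for $B$. The probability that $B$ visits $0$ before $c$ is thus at most

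$$2\sum_{y=r}^ce^{-V(y)}\le2(\ell_0+1)e^{-\delta r}+2Ne^{-g}=o(1).$$

Once $B$ has reached $c$, (3.4) shows that it visits $0$ within time $t$ with probability at most $et\,e^{-2\Gamma}=o(1)$. The symmetric bounds hold for $A$, and (3.1) rules out exceptional marks. Therefore

$$\mathbf P_\omega\{\sigma_0(s)=1,\ \forall s\le t\}\ge\tfrac34\qquad\text{on }\mathcal E. \tag{6.1}$$

This completes the proof of (1.6). □

6.3. *Persistence of the quenched mean: the upper bound.* We have to compare the event in Fact 2.2 with versions of it that allow a margin. We do so by inserting a short increasing piece of path at the origin.

Let $L_0:=m^2$. Let $\widetilde W$ be obtained from $W$ by removing the piece on $[-L_0,L_0]$ and gluing the two remaining parts at the origin. It is a Brownian motion independent of the removed piece. Let $\mathcal D$ be the event that $W$ has no drop larger than $m$ on $[-L_0,L_0]$ and that

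$$W(0)-W(-L_0)\ge10m,\qquad W(L_0)-W(0)\ge10m .$$

By scaling, $P(\mathcal D)$ is a positive constant. Except with negligible probability, the $\Gamma$-slopes of $W$ and $\widetilde W$ containing $0$ lie in $[-N/2,N/2]$. The same is then true at all smaller scales, and we assume this below.

Let $\mathcal F(W)$ be the event that $-W$ has no witness at $0$ in $[-N+1,N-1]$, with margin $2m$, at any scale $\gamma\le\Gamma$. Proposition 4.3, applied at the times $e^\gamma$, gives

$$P\{\mathbf E_\omega[\sigma_0(s)]>0,\ \forall s\le t\}\le P(\mathcal F(W))+\text{a negligible term}. \tag{6.2}$$

We claim that on $\mathcal D\cap\mathcal F(\widetilde W)$, we have $S_\gamma(0)=1$ for all $\gamma\in[2m,\Gamma-3m]$. Suppose instead that $0$ belongs to a downward $\gamma$-slope $[u,v]$ of $W$.

This slope cannot be contained in $[-L_0,L_0]$, where the drops are at most $m$. If $u\le-L_0$, then $W(v)\le W(-L_0)$, which forces $v>L_0$. Similarly, $v\ge L_0$ forces $u<-L_0$. Thus the slope contains the removed piece in its interior.

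Removing the piece leaves an interval on which $\widetilde W$ falls by at least $\gamma+20m$ and has no rise larger than $\gamma$. For $-\widetilde W$, the last two conditions in (1.2) hold on this interval with margin $2m$, since every increment across the origin has decreased by at least $20m$. We have found a witness at scale $\gamma+3m$ with margin $2m$, which contradicts $\mathcal F(\widetilde W)$.

By independence and Fact 2.2,

$$P(\mathcal D)\,P(\mathcal F(\widetilde W))\le C(m/\Gamma)^\beta .$$

Since $\widetilde W$ and $W$ have the same law, (6.2) and its symmetric version give the upper bound in (1.5).

6.4. *Persistence of the quenched mean: the lower bound.* Suppose that $\mathcal D$ holds, and that the slope of $\widetilde W$ containing $0$ is upward at all scales in $[m,\Gamma]$. By Fact 2.2, this has probability at least $(m/\Gamma)^\beta/C$.

For $\gamma\in[5m,\Gamma]$, let $[u,v]$ be that slope at scale $\gamma-4m$. On $[u-L_0,v+L_0]$, the path $W$ rises by at least $\gamma+16m$ and has no drop larger than $\gamma-3m$. Moreover,

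$$\min_{[0,\,v+L_0]}W\ge W(u-L_0)+9m,\qquad\max_{[u-L_0,\,0]}W\le W(v+L_0)-9m .$$

This interval is thus a witness for $W$ at scale $\gamma$ with margin $2m$. By Proposition 4.3, the event

$$\mathcal A_1:=\{\mathbf E_\omega[\sigma_0(s)]>0,\ \forall s\in[e^{5m},t]\}$$

has probability at least $\Gamma^{-\beta}/C$.

For the earlier times, apply (6.1) with $e^{5m}$ in place of $t$, and with the corresponding value of $N$. This is allowed because $4J\ge\Gamma\ge10m$. It shows that the event

$$\mathcal A_0:=\{\mathbf E_\omega[\sigma_0(s)]>0,\ \forall s\in[0,e^{5m}]\}$$

has probability at least $(5m)^{-3}$.

Both events are increasing in the independent variables $(h_x,\sigma_x(0))_{x\in\mathbb Z}$. By Harris's inequality,

$$\overline\Pi(t)\ge P(\mathcal A_0)\,P(\mathcal A_1)\ge\Gamma^{-\beta}(\log\Gamma)^{-C}.$$

This completes the proof of Theorem 1.3. □
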